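# Every automatic presentation of (ℤ,+) is equivalent to a Pisot numeration system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all codings of the integers by words in which a finite automaton can check addition. Each has the same regular relations as a numeration system based on a Pisot number, and this number is unique up to multiplicative dependence. In particular, the order of ℤ is regular in every automatic presentation of (ℤ,+), which settles an open problem on automatic structures. We also characterize the greedy positional numeration systems with regular addition. The method resembles an idea from the theory of Cantor real bases: a word is evaluated in all shifts of a position-dependent numeration system at once.

## 1. Introduction

An *automatic presentation* of a commutative monoid $G$ is a surjection $\nu:L\to G$ from a regular language such that a synchronous finite automaton recognizes the relation $\nu(x)+\nu(y)=\nu(z)$ [12]. Let $\mathrm{Reg}(\nu)$ be the class of relations on $G$, of all arities, whose preimages are recognized by such automata. Following Bárány [1], two presentations are *equivalent* if these classes coincide. A relation is *intrinsically regular* if it is regular in every presentation [13].

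> **Problem.** Is there an automatic presentation of $(\mathbb Z,+)$ in which the set of nonnegative integers is not regular?

This is stated as open by Jain, Khoussainov, Stephan, Teng and Zou [11], and again by Berdinsky, Jain, Khoussainov and Stephan [2, Remark 3].

### Previous results

Nearby structures do have such presentations. Khoussainov, Rubin and Stephan [13] gave one for $\mathbb Z$ with the successor function in place of addition. Nies and Semukhin [14] presented $(\mathbb Z^2,+)$ so that no nontrivial cyclic subgroup is regular. For arbitrary presentations of $(\mathbb N,+)$, [2] proves that $\nu(w)$ is at most exponential in the length of $w$. It leaves even this question open for $(\mathbb Z,+)$.

A *Pisot number* is a real algebraic integer $\beta>1$ whose other conjugates have modulus less than 1. Frougny and Solomyak [9] and Bruyère and Hansel [4] proved that addition is regular in linear numeration systems defined by the minimal polynomial of a Pisot number. Carton, Couvreur, Delacourt and Ollinger [6] extended this to abstract numeration systems of Pisot type. A partial converse in [9] concerns normalization in systems defined by the minimal polynomial of a Perron number. Charlier and Kreczman [8] used alternate bases to characterize the positional systems whose set of greedy representations is regular, a weaker property than regularity of addition.

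### New results

For a Pisot number $\beta$ with conjugates $\beta=\lambda_1,\dots,\lambda_d$, define integers $U_n^\beta$ by
$$\sum_{n\ge0}U_n^\beta t^n=\prod_{i=1}^d(1-\lambda_it)^{-1}.$$
On a large enough symmetric set of digits, $\nu_\beta(w)=\sum w_nU_n^\beta$ is a presentation of $(\mathbb Z,+)$ (Section 3). Put $\mathcal R_\beta=\mathrm{Reg}(\nu_\beta)$. An integer $\beta$ gives the usual base $\beta$, and the golden ratio gives the Fibonacci system.

**Theorem 1.** For every automatic presentation $\nu$ of $(\mathbb Z,+)$ there is a Pisot number $\beta$ with $\mathrm{Reg}(\nu)=\mathcal R_\beta$. Moreover, $\mathcal R_\alpha=\mathcal R_\beta$ if and only if $\alpha^i=\beta^j$ for some $i,j\ge1$. Both statements also hold for $(\mathbb N,+)$, with $\mathcal R_\beta$ restricted to relations on $\mathbb N$.

The new part is the existence of $\beta$. Uniqueness is a weak form of known Cobham-type theorems [3], and we include a short proof.

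**Corollary 2.**

1. The order, and hence $\mathbb N$, is regular in every automatic presentation of $(\mathbb Z,+)$.
2. In every such presentation, $|\nu(w)|$ is at most exponential in the length of $w$.
3. The intrinsically regular relations of $(\mathbb Z,+)$ are exactly the relations first-order definable in $(\mathbb Z,+,<)$.

A *positional system* is a strictly increasing integer sequence $U$ with $U_0=1$ and bounded ratios $U_{n+1}/U_n$. Every natural number has a unique *greedy* representation $\sum w_nU_n$, characterized by $w_n\in\mathbb N$ and
$$\sum_{j<n}w_jU_j<U_n\quad\text{for all }n.\tag{1}$$
Call $U$ *addable* if these representations form an automatic presentation of $(\mathbb N,+)$.

**Theorem 3.** A positional system $U$ is addable if and only if there are $p\ge1$, a Pisot number $\delta$, positive $\gamma_0,\dots,\gamma_{p-1}\in\mathbb Q(\delta)$ and rationals $c_0,\dots,c_{p-1}$ with the following properties. Put $\gamma_p=\delta\gamma_0$ and $\beta_i=\gamma_{i+1}/\gamma_i$. Then for $0\le i<p$:

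- (a) $U_{pn+i}=\mathrm{Tr}_{\mathbb Q(\delta)/\mathbb Q}(\gamma_i\delta^n)+c_i$ for all large $n$;
- (b) $c_i=0$ whenever $\beta_i>1$.

Here $\beta_i=\lim_n U_{pn+i+1}/U_{pn+i}\ge1$. Up to indexing, $(\beta_0,\dots,\beta_{p-1})$ is the alternate base attached to $U$ in [8], and its product is $\delta$. The constants $c_i$ can be nonzero: the system $U_{2n}=3^n$, $U_{2n+1}=3^{n+1}-1$ is addable.

### Method

Charlier and Cisternino [7] study a position-dependent base $\boldsymbol\beta$ together with all its shifts $\boldsymbol\beta^{(n)}$. They evaluate the tails of a word in the shifted bases, and obtain finite automata when the shifted data are periodic. Our argument also involves shifts but runs in the opposite direction, starting from the automaton.

Section 4 shows that every presentation of an abelian group can be recoded as a numeration system with position-dependent digit weights. Its shifted systems are then defined, and Section 5 shows that for $\mathbb Z$ the weights can be chosen linearly recurrent. Section 6 sends an integer to the sequence of values of its tail in all the shifted systems. This map is additive up to a bounded error, and that forces the Pisot property.

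## 2. Conventions

Every alphabet is finite and has a blank letter $\diamond$. For digit alphabets the blank is $0$. A *word* is a finite sequence of letters. A *string* is an infinite sequence $w_0w_1\cdots$ that is eventually blank, and its length $|w|$ is the least position from which it is blank. Padding turns words into strings. A tuple of strings is a string over the product alphabet.

A set $X$ of strings is *regular* if $\{u:u\diamond^\omega\in X\}$ is a regular language. Equivalently, $X$ has finitely many *residuals* $u^{-1}X=\{v:uv\in X\}$, where $u$ ranges over words. This is the usual synchronous notion, and automata may read in either direction. Positions are coded in unary.

We use three standard facts.

- **(F1)** A relation first-order definable from regular relations is regular [12]. The letter tests "$w_n=a$", the order on positions and the length-lexicographic order are regular.
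- **(F2)** If a function $f$ has a regular graph, then $|f(x_1,\dots,x_k)|\le\max_i|x_i|+O(1)$ [12].
- **(F3)** A regular language of superpolynomial growth contains a set $r\{u,u'\}^*z$ with $u\ne u'$ of equal length. Indeed, some state of its trim deterministic automaton has two noncommuting cycle labels $c,c'$, since otherwise growth is polynomial (see [15]). Take $u=cc'$ and $u'=c'c$.

By (F1), two presentations $\nu,\nu'$ are equivalent if the relation $\nu(w)=\nu'(w')$ is regular. The following operations preserve $\mathrm{Reg}(\nu)$:

- restricting to length-lexicographically least codes, which makes $\nu$ bijective;
- *recoding* along a bijection with regular graph;
- *blocking*, that is, treating each $p$ consecutive letters as one letter.

We write $\mathrm{Add}=\{(x,y,z)\in L^3:\nu(x)+\nu(y)=\nu(z)\}$.

## 3. Pisot presentations

This section contains classical arguments (compare [4, 6, 9]) in the form we need.

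Let $\beta$ be Pisot, $K=\mathbb Q(\beta)$ and $\mathrm{Tr}=\mathrm{Tr}_{K/\mathbb Q}$. A *$\beta$-valuation* on a regular set $L$ is a function
$$f(w)=e(w)+\mathrm{Tr}\,\xi(w),\qquad \xi(w)=\sum_{n\ge0}\gamma(w_n)\beta^n.\tag{2}$$
Here $\gamma$ maps letters into $K$, $\gamma(\diamond)=0$, and $e:L\to\mathbb Q$ has finite range and regular fibres.

**Lemma 4.** For a $\beta$-valuation $f$, the sets $\{f=0\}$ and $\{f>0\}$ are regular.

*Proof.* As $w$ ranges over all strings, the numbers $\xi(w)$ have a common denominator and their other conjugates are uniformly bounded. Hence $f=\xi+O(1)$, and only finitely many values of $\xi$ lie in any interval $[-B,B]$.

Take $B$ greater than $\sup|f-\xi|$ and $\max|\gamma|/(\beta-1)$. Since $\xi(aw)=\gamma(a)+\beta\xi(w)$, each of the conditions $\xi>B$ and $\xi<-B$ persists when a letter is prefixed. So a right-to-left automaton can store $\xi$ exactly while $|\xi|\le B$, and its sign afterwards. Its last state and $e(w)$ determine the sign of $f(w)$. ∎

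Rational linear combinations of $\beta$-valuations in separate variables are $\beta$-valuations on tuples. Consequently:

> (∗) Every $\beta$-valuation with image $\mathbb Z$ is an automatic presentation in which the order is regular, and any two of them are equivalent.

Let $M$ be the minimal polynomial of $\beta$. Partial fractions give $U_n^\beta=\mathrm{Tr}(c\beta^n)\sim c\beta^n$, where $c=\beta^{d-1}/M'(\beta)>0$. For large $n_0$, the sequence $U_0^\beta=1,U_{n_0}^\beta,U_{n_0+1}^\beta,\dots$ is therefore a positional system, and it represents every natural number with bounded digits. So $\nu_\beta$ is a $\beta$-valuation onto $\mathbb Z$, and the common class of regular relations in (∗) is $\mathcal R_\beta$.

**Lemma 5.** Let $\alpha,\beta$ be Pisot. If $\alpha^i=\beta^j$ for some $i,j\ge1$, then $\mathcal R_\alpha=\mathcal R_\beta$. Otherwise some subset of $\mathbb N$ lies in $\mathcal R_\beta$ but not in $\mathcal R_\alpha$.

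*Proof.* No nonidentity embedding of $K$ fixes $\beta^j$, so $\mathbb Q(\beta^j)=K$. Blocking by $j$ thus turns a $\beta$-valuation into a $\beta^j$-valuation. This proves the first claim.

The set $X=\{U_n^\beta:n\ge n_0\}$ lies in $\mathcal R_\beta$. Suppose it lies in $\mathcal R_\alpha$, and take a bijective $\alpha$-valuation $f$ onto $\mathbb Z$. By pumping, $f^{-1}(X)$ contains pairwise distinct strings $ru^kz$, $k\ge0$, with $u$ of length $\ell\ge1$. Summing a geometric series gives $f(ru^kz)=A\alpha^{k\ell}+O(1)$. These values are distinct integers, so $A\ne0$. Writing them as $U_{n_k}^\beta$, we get $\beta^{n_{k+1}-n_k}\to\alpha^\ell$. Hence $\alpha^\ell$ is a positive power of $\beta$. ∎

## 4. Every presentation has digit weights

In this section $G$ is any abelian group and $\nu:L\to G$ is a bijective presentation. Let $C$ be the number of residuals of $\mathrm{Add}$.

**Lemma 6.** Let $u_1,\dots,u_m$ be words of the same length $n$, and let $v_1,\dots,v_m$ be strings with all $u_iv_j\in L$. As $\pi$ ranges over the permutations of $\{1,\dots,m\}$, the sum $\sum_i\nu(u_iv_{\pi(i)})$ takes at most $C^{2(m-1)}$ values.

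*Proof.* Cut every string into its prefix of length $n$ and its tail. For $(x,y,z)\in\mathrm{Add}$, let $s$ be the residual of $\mathrm{Add}$ by the prefix of this triple. Two triples with the same $s$ can exchange tails and remain in $\mathrm{Add}$. Since $z$ is a function of $(x,y)$, it follows that:

- $s$ and the prefixes of $x,y$ determine the prefix of $z$;
- $s$ and the tails of $x,y$ determine the tail of $z$.

Add the $m$ terms in the order in which their prefixes are $u_1,\dots,u_m$. The prefix of the code of the sum is determined by $m-1$ residuals, so it has at most $C^{m-1}$ possible values as $\pi$ varies. Now add the terms in the order in which their tails are $v_1,\dots,v_m$. The sum is the same, and its tail has at most $C^{m-1}$ possible values. ∎

For a residual $q$ of $L$ and $v,v'\in q$, put
$$D_n(q;v,v')=\{\nu(uv)-\nu(uv'):\ u\text{ has length }n,\ u^{-1}L=q\}.$$
Write $v\sim_qv'$ if the cardinality of this set is bounded independently of $n$. This is an equivalence relation on $q$, because $D_n(q;v,v'')\subseteq D_n(q;v,v')+D_n(q;v',v'')$.

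**Lemma 7.** The relation $\sim_q$ has finitely many classes.

*Proof.* Suppose that $v_1,v_2,\dots\in q$ are pairwise inequivalent. Fix $m$ with $m!>C^{2(m-1)}$. Let $R_k\subseteq L^{2k}$ be the regular relation $\sum_{i\le k}\nu(x_i)=\sum_{i\le k}\nu(y_i)$.

*Making the tails homogeneous.* Colour a pair $i<j$ by the set of residuals of $R_2$ that contain $(v_i,v_j,v_j,v_i)$. Colour a tuple $b_1<\dots<b_m$ by recording, for each pair of permutations $\pi,\pi'$, which residuals of $R_m$ contain
$$(v_{b_{\pi(1)}},\dots,v_{b_{\pi(m)}},v_{b_{\pi'(1)}},\dots,v_{b_{\pi'(m)}}).$$
There are finitely many colours. By Ramsey's theorem we pass to an infinite subsequence on which both colourings are constant.

*Choosing the prefixes.* Since $v_1\not\sim_qv_2$, for every $N$ there are words $u_1,\dots,u_N$ of equal length, all with residual $q$, such that the elements $\nu(u_av_1)-\nu(u_av_2)$ are distinct. The equation
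$$\nu(u_av_i)-\nu(u_av_j)=\nu(u_{a'}v_i)-\nu(u_{a'}v_j)\tag{3}$$
says that $(v_i,v_j,v_j,v_i)\in(u_a,u_{a'},u_a,u_{a'})^{-1}R_2$. The colouring of pairs is constant, so (3) fails whenever $a\ne a'$ and $i<j$.

Colour $a_1<\dots<a_m$ by the residual of $R_m$ by $(u_{a_1},\dots,u_{a_m},u_{a_1},\dots,u_{a_m})$. For $N$ large, the finite Ramsey theorem gives $2m$ of the words on which this colouring is constant. Rename them $u_1,\dots,u_{2m}$.

*The contradiction.* For fixed $\pi,\pi'$, the truth of
$$\sum_{k=1}^m\nu(u_{a_k}v_{b_{\pi(k)}})=\sum_{k=1}^m\nu(u_{a_k}v_{b_{\pi'(k)}})\tag{4}$$
is now independent of the increasing tuples $(a_k)$ and $(b_k)$. By Lemma 6 and the choice of $m$, equation (4) holds for some $\pi\ne\pi'$.

Choose $i$ with $j:=\pi(i)\ne\pi'(i)$. Set $a_k=2k$ for $k\ne i$ and $b_k=2k$ for $k\ne j$. Take the alternating sum of the four instances of (4) with $a_i\in\{2i-1,2i\}$ and $b_j\in\{2j-1,2j\}$. Every term that depends on at most one of these two choices cancels. On the left only the term $k=i$ depends on both, and on the right no term does. We obtain
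$$\nu(u_{2i-1}v_{2j-1})-\nu(u_{2i-1}v_{2j})=\nu(u_{2i}v_{2j-1})-\nu(u_{2i}v_{2j}).$$
This is an instance of (3) that was shown to fail. ∎

**Proposition 8.** After a recoding, there are *weights* $g_a:\mathbb N\to G$, one for each letter $a$, such that $g_\diamond=0$ and
$$\nu(w)=\sum_{n\ge0}g_{w_n}(n)\qquad(w\in L).\tag{5}$$

*Proof.* Write $v\approx v'$ if the strings $v,v'$ belong to the same residuals of $L$ and satisfy $v\sim_qv'$ for each of those residuals $q$. By Lemma 7, $\approx$ has finitely many classes. Also $v\approx v'$ implies $av\approx av'$ for every letter $a$, because
$$D_n(q;av,av')\subseteq D_{n+1}(a^{-1}q;v,v').$$
So a right-to-left finite automaton computes the classes of all tails of a string.

Choose a representative of each class, with the blank string representing its own class. Let $\overline v$ denote the representative of $v$. If $x=uv\in L$ with $u$ of length $n$, put $x^{[n]}=u\overline v\in L$. The map $(x,n)\mapsto x^{[n]}$ has a regular graph, and $x^{[n]}=x$ for $n\ge|x|$. Define
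$$d_0(x)=\nu(x^{[1]}),\qquad d_n(x)=\nu(x^{[n+1]})-\nu(x^{[n]})\quad(n\ge1).$$
Then $\nu(x)=\sum_nd_n(x)$, with finitely many nonzero terms.

The function $d_0$ has finite range. If $x=uav$ with $u$ of length $n\ge1$, and $q=u^{-1}L$, then $d_n(x)\in D_n(q;a\overline v,\overline{av})$. Only finitely many triples $(q,a\overline v,\overline{av})$ occur, and each satisfies $a\overline v\sim_q\overline{av}$. Hence the sets $E_n=\{0\}\cup\{d_n(x):x\in L\}$ have bounded cardinality.

List $E_n$ as $g_0(n)=0,g_1(n),\dots$, with the nonzero elements in the length-lexicographic order of their codes. Set unused weights to zero. Let $c_n(x)$ be the index of $d_n(x)$ in the list of $E_n$.

For each of the finitely many indices $k$, the relation "$c_n(x)=k$" is first-order definable from the regular relations above. By (F1), the map $x\mapsto c_0(x)c_1(x)\cdots$ has a regular graph. It is injective because $\nu(x)=\sum_ng_{c_n(x)}(n)$. This is the required recoding. ∎

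## 5. The shifted systems and linear recurrence

From now on $G=\mathbb Z$, and we allow weights with values in $\mathbb Q$.

Call a bijective presentation *stationary* if, for both $X=L$ and $X=\mathrm{Add}$, the set of residuals of $X$ by words of length $n$ is the same for all $n\ge1$. In any presentation the set for $n$ determines the set for $n+1$, so these sets are eventually periodic. Blocking by a large common multiple of the periods gives a stationary presentation. Blocking preserves (5): the block $a_0\cdots a_{p-1}$ has weight $\sum_ig_{a_i}(pn+i)$ at position $n$.

Assume that $\nu$ is stationary and satisfies (5). In analogy with [7], the value of a string in the *$n$-th shifted system* is
$$\mathrm{val}_n(v)=\sum_{j\ge0}g_{v_j}(n+j).$$
If $uv\in L$ and $u$ has length $n$, then $\nu(uv)=\mathrm{val}_0(u)+\mathrm{val}_n(v)$.

Let $\mathcal S$ be the set of nonempty residuals of $\mathrm{Add}$ by nonempty words.

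**Lemma 9.** For $s\in\mathcal S$ and $n\ge1$, the *carry*
$$\kappa_s(n)=\mathrm{val}_n(x)+\mathrm{val}_n(y)-\mathrm{val}_n(z)$$
does not depend on the choice of $(x,y,z)\in s$.

*Proof.* By stationarity, $s=(u_1,u_2,u_3)^{-1}\mathrm{Add}$ for some words $u_i$ of length $n$. The carry then equals $\mathrm{val}_0(u_3)-\mathrm{val}_0(u_1)-\mathrm{val}_0(u_2)$. ∎

**Proposition 10.** Without changing $L$ or $\nu$, the weights can be chosen so that every series $\sum_ng_a(n)t^n$ lies in $\mathbb Q(t)$.

*Proof.* For a triple of letters $\mathbf a=(a_1,a_2,a_3)$, write $h_{\mathbf a}=g_{a_1}+g_{a_2}-g_{a_3}$. The weights and carries satisfy:

1. $h_{\mathbf a}(0)+\kappa_s(1)=0$ whenever $s=\mathbf a^{-1}\mathrm{Add}\ne\emptyset$;
2. $\kappa_s(n)=h_{\mathbf a}(n)+\kappa_{s'}(n+1)$ for $n\ge1$, whenever $s\in\mathcal S$ and $s'=\mathbf a^{-1}s\ne\emptyset$;
3. $g_\diamond=0$, and $\kappa_s=0$ whenever $s$ contains the blank string.

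Let $(g',\kappa')$ be any rational-valued solution of these equations, and put $\nu'(w)=\sum_ng'_{w_n}(n)$. Telescoping along the residuals of a triple $(x,y,z)\in\mathrm{Add}$ gives $\nu'(x)+\nu'(y)=\nu'(z)$. Thus $\nu'\circ\nu^{-1}:\mathbb Z\to\mathbb Q$ is a homomorphism. If $g'$ agrees with $g$ at all positions up to $|\nu^{-1}(1)|$, this homomorphism fixes $1$, and so $\nu'=\nu$.

It remains to find such a solution with rational generating series. Keep the numbers $g_a(0)$ and $\kappa_s(1)$ fixed, so that the first condition holds. For a sequence $f$, write $\widehat f=\sum_{n\ge1}f(n)t^{n-1}$. The second condition becomes
$$\widehat\kappa_{s'}-t\,(\widehat\kappa_s-\widehat h_{\mathbf a})=\kappa_{s'}(1).$$
Together with the third, this is a finite linear system over $\mathbb Q(t)$ in the unknowns $\widehat g_a,\widehat\kappa_s$.

By Gaussian elimination, our given solution has the form $Y_0+\sum_if_iY_i$. Here $Y_0$ is a solution over $\mathbb Q(t)$, the finitely many $Y_i$ solve the homogeneous system over $\mathbb Q(t)$, and $f_i\in\mathbb Q((t))$. Truncating each $f_i$ at a high order gives a solution over $\mathbb Q(t)$ that agrees with the given one to any prescribed order. In particular, its entries are power series with the required initial coefficients. ∎

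*Remark.* This proof works for every subgroup of $\mathbb Q$ that contains $1$. The coefficients of finitely many rational series lie in one ring $\mathbb Z[1/N]$. So it also gives Tsankov's theorem [16] that $(\mathbb Q,+)$ has no automatic presentation, without using Freiman's theorem.

## 6. The Pisot number

Let $\nu$ be a stationary presentation of $\mathbb Z$ satisfying (5), whose weights have rational generating series.

In this section sequences are indexed by $n\ge1$, and $T$ is the shift $(Tf)(n)=f(n+1)$. Let $V$ be the $\mathbb Q$-span of all the sequences $T^jg_a$. It is finite-dimensional and $T$-invariant. Its real span $V_{\mathbb R}$ is identified with $V\otimes\mathbb R$.

Let $\mathcal T$ be the set of strings obtained by deleting the first letter of a string of $L$. By stationarity, $\mathcal T$ is closed under deleting the first letter. Define
$$\Phi(v)=(\mathrm{val}_n(v))_{n\ge1}\in V,\qquad\text{so that}\qquad\Phi(av)=g_a+T\Phi(v).\tag{6}$$

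**Proposition 11.** There is a real number $\beta$ such that $|\beta|$ is Pisot and:

- (i) the space $W=\{(\mathrm{Tr}(\xi\beta^{n-1}))_{n\ge1}:\xi\in\mathbb Q(\beta)\}$ lies in $V$, and $\Phi(\mathcal T)$ is finite modulo $W$;
- (ii) after a recoding and blocking by 2, $\nu$ is a $\beta^2$-valuation.

*Proof.* **Step 1: $\Phi(\mathcal T)$ stays near a line.** For $x\in\mathbb Z$, let $v_x$ be the code of $x$ without its first letter, and put $\varphi(x)=\Phi(v_x)$. By Lemma 9,
$$\varphi(x)+\varphi(y)-\varphi(x+y)\in\{\kappa_s:s\in\mathcal S\},$$
which is a finite set. We apply Hyers's argument [10]. Consecutive terms of $2^{-k}\varphi(2^kx)$ differ by $O(2^{-k})$, uniformly in $x$. So the limit exists, is within a constant of $\varphi(x)$, and is additive in $x$. Hence there is $\theta\in V_{\mathbb R}$ with
$$\varphi(x)=x\theta+O(1).\tag{7}$$
If the code of $x$ begins with $a$, then $x=g_a(0)+\varphi(x)(1)$. Therefore $\theta(1)=1$.

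**Step 2: the line is invariant.** Let $av_x$ be the code of $x$. By stationarity, some two-letter word $bc$ has the same residual as $a$. Then $bcv_x$ codes an integer $x'$, and $\varphi(x')=g_c+T\varphi(x)$. By (7), $xT\theta=x'\theta+O(1)$. Dividing by $x$ and letting $x\to\infty$ gives $T\theta=\beta\theta$ for some real $\beta$. So $\theta(n)=\beta^{n-1}$, where $0^0=1$.

Since $\beta$ is an eigenvalue of a rational linear map, it is algebraic. Let $M$ be its minimal polynomial and $K=\mathbb Q(\beta)$. The map
$$\iota(\xi)=(\mathrm{Tr}(\xi\beta^{n-1}))_{n\ge1}$$
is injective on $K$, because the trace form is nondegenerate. By dimension, its image $W$ is the space of all rational sequences killed by $M(T)$.

We have $T\iota(\xi)=\iota(\beta\xi)$, so $W$ has no proper nonzero $T$-invariant subspace. The operator $M(T)$ kills $\theta$, so it is singular on $V$. Thus $V\cap W\ne0$, and hence $W\subseteq V$. Also $\theta\in W_{\mathbb R}$.

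**Step 3: integrality.** Let $\Lambda$ be the group of integer sequences in $V$. It is $T$-invariant. It is discrete in $V_{\mathbb R}$, since finitely many coordinates determine an element of $V_{\mathbb R}$.

Let $v,v'\in a^{-1}L$ for a letter $a$. For each $n\ge1$, choose $u$ of length $n$ with $u^{-1}L=a^{-1}L$. Then
$$\mathrm{val}_n(v)-\mathrm{val}_n(v')=\nu(uv)-\nu(uv')\in\mathbb Z.$$
So $\Phi(\mathcal T)$ lies in finitely many cosets of $\Lambda$ in $V$. By (7), $\theta$ lies in the real span of $\Lambda$. Therefore $\beta$ is an eigenvalue of an integer matrix, and is an algebraic integer.

The image of $\Phi(\mathcal T)$ in the rational space $V/W$ lies in a finitely generated subgroup, and such a subgroup is discrete in $(V/W)\otimes\mathbb R$. The image is bounded by (7), so it is finite. This proves (i).

**Step 4: digits in $K$.** Choose a $\mathbb Q$-linear projection $P:V\to W$. For $v\in\mathcal T$, write
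$$\Phi(v)=\iota(\xi(v))+\rho(v),\qquad\rho(v)=(1-P)\Phi(v).$$
By (i), $\rho$ has finite range. For $av\in\mathcal T$, equation (6) gives
$$\rho(av)=(1-P)(g_a+T\rho(v)),\qquad\xi(av)=\iota^{-1}P(g_a+T\rho(v))+\beta\xi(v).$$
So a right-to-left finite automaton computes $\rho$ on all tails. It also computes digits $\gamma_j(v)$, in a fixed finite subset of $K$ and zero for $j\ge|v|$, such that $\xi(v)=\sum_j\gamma_j(v)\beta^j$.

Recode $av\in L$ by adding $\gamma_0(v)\gamma_1(v)\cdots$ as a second track. Then
$$\nu(av)=\big(g_a(0)+\rho(v)(1)\big)+\mathrm{Tr}\,\xi(v)$$
has the form (2), where the first summand $e$ has finite range and regular fibres.

Applying $P$ to (7) gives $\iota(\xi(v_x))=x\theta+O(1)$. Now
$$\iota(\xi)=\sum_\sigma\sigma(\xi)\,(\sigma(\beta)^{n-1})_{n\ge1},$$
where $\sigma$ runs over the embeddings $K\to\mathbb C$. These geometric sequences are linearly independent, and the one for the identity embedding is $\theta$. Therefore
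$$\xi(v_x)=x+O(1),\qquad\sigma(\xi(v_x))=O(1)\quad(\sigma\ne\mathrm{id}).\tag{8}$$

**Step 5: the conjugates.** Apply (F2) to the maps $x\mapsto2x$ and $x\mapsto2x+1$. It shows that the code of an integer $x\ge2$ has length $O(\log x)$. If $|\beta|\le1$, then $\xi(v_x)=O(\log x)$, contradicting (8). So $|\beta|>1$.

The same length bound shows that the recoded language has exponential growth. By (F3), it contains all strings $ru_0\cdots u_{k-1}z$ with $k\ge0$ and $u_i\in\{u,u'\}$, where $u\ne u'$ have the same length $\ell$. Replacing $u$ by $u'$ at the indices in a set $I$ changes $\xi$ by
$$\eta\sum_{i\in I}\beta^{\ell i},$$
for a fixed $\eta\in K$. If $\eta=0$, then for each $k$ these $2^k$ strings have the same $\xi$. Since $e$ has finite range, this contradicts the injectivity of $\nu$. So $\eta\ne0$.

Let $\sigma\ne\mathrm{id}$. By (8), the sums $\sum_{i\in I}\sigma(\beta)^{\ell i}$ are bounded uniformly over all finite $I\subseteq\mathbb N$. A complex series with bounded finite subsums converges absolutely, so $|\sigma(\beta)|<1$.

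Thus $|\beta|$ and $\beta^2$ are Pisot, and $\mathbb Q(\beta^2)=K$. Blocking by 2 gives (ii). ∎

**Proof of Theorem 1.** Make the presentation bijective and apply Proposition 8. Block it to be stationary, then apply Propositions 10 and 11. The result is an equivalent presentation that is a valuation for a Pisot number. Statement (∗) and Lemma 5 complete the proof for $\mathbb Z$.

A presentation of $(\mathbb N,+)$ extends to one of $(\mathbb Z,+)$ by prefixing a sign letter, since signed addition is definable by cases. The regular relations on $\mathbb N$ are unchanged. This gives existence for $\mathbb N$, and Lemma 5 again gives uniqueness. ∎

**Proof of Corollary 2.** Part 1 follows from Theorem 1 and (∗).

For part 2, a $\beta$-valuation is $O(\beta^{|w|})$. Passing to least codes and blocking do not increase lengths, and by (F2) each recoding increases them by at most a constant.

For part 3, relations definable in $(\mathbb Z,+,<)$ are intrinsically regular by part 1 and (F1). Conversely, an intrinsically regular relation is regular in signed base 2 and in signed base 3. The Cobham–Semenov theorem (see [5]) states that a subset of $\mathbb N^k$ regular in two multiplicatively independent integer bases is definable in $(\mathbb N,+)$. Apply it in each orthant. ∎

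## 7. Proof of Theorem 3

**Necessity.** Let $U$ be addable. Code a negative integer by negating the greedy digits of its absolute value. This gives a bijective presentation of $(\mathbb Z,+)$ with weights $g_a(n)=aU_n$. Their generating series are rational, because $U_n$ counts the strings of length at most $n$ in the regular set of greedy strings.

Block by some $p_0$ to make the presentation stationary. The generating series remain rational, so Proposition 11 supplies $\beta$ and $W$. For $m\ge p_0$, put
$$U^{(m)}=(U_{m+p_0(n-1)})_{n\ge1},\qquad\text{so that}\qquad TU^{(m)}=U^{(m+p_0)}.$$
If $w$ is greedy and $v$ is $w$ without its first block, then $\Phi(v)=\sum_{m\ge p_0}w_mU^{(m)}$. Hence
$$\Big\{\sum_{m\ge p_0}w_mU^{(m)}:\ w\text{ greedy}\Big\}\ \text{ is finite modulo }W.\tag{9}$$

A string whose only nonzero digit is a single 1 is greedy. So the $U^{(m)}$ are finite in number modulo $W$, and there is an even $N\ge2$ with $(T^N-1)U^{(m)}\in W$ for all large $m$. The operator $T^N-1$ is invertible on $W$. Thus for large $m$ there is a unique decomposition
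$$U^{(m)}=\omega^{(m)}+c^{(m)},\qquad\omega^{(m)}\in W,\quad T^Nc^{(m)}=c^{(m)}.$$

Put $p=Np_0$ and $\delta=\beta^N$. Then $\delta$ is Pisot and $\mathbb Q(\delta)=\mathbb Q(\beta)$. Uniqueness gives $\omega^{(m+p)}=T^N\omega^{(m)}$ and $c^{(m+p)}=c^{(m)}$. Evaluating at $n=1$ yields (a), with $c_i=c^{(m)}(1)$ for large $m\equiv i\pmod p$. Since $U_{pn+i}=\gamma_i\delta^n+O(1)$ tends to infinity, $\gamma_i>0$.

Suppose that $\beta_i>1$, and put $m_k=prk+i$ for $k\ge1$. As $r\to\infty$, uniformly in $k$,
$$U_{m_1}+\dots+U_{m_k}=(1+o(1))\gamma_i\delta^{rk},\qquad U_{m_k+1}=(1+o(1))\beta_i\gamma_i\delta^{rk}.$$
Fix $r$ large. By (1), for every $k$ the string with ones at $m_1,\dots,m_k$ and zeros elsewhere is greedy. Its sum in (9) is congruent to $kc^{(m_1)}$ modulo $W$. Finiteness forces $c^{(m_1)}\in W$. This sequence is killed by $T^N-1$, so it is zero. Hence $c_i=0$, which is (b).

**Sufficiency.** Assume (a) and (b). Since $U$ is increasing, all $\beta_i\ge1$. Call a position $m$ *exceptional* if $\beta_{m\bmod p}=1$. By (a), there is $B$ with $U_{m+1}-U_m\le B$ for all exceptional $m$. Choose $m_0$ such that $U_{m_0}>B$ and (a) holds at all positions from $m_0$ on.

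Suppose that a greedy string has $w_m\ne0$ at an exceptional position $m$. Then (1) gives
$$\sum_{j<m}w_jU_j<U_{m+1}-U_m\le B,$$
so $w_j=0$ for $m_0\le j<m$. Let $H$ bound the greedy digits. It follows that every greedy string lies in the regular set $L^+$ of strings over $\{0,\dots,H\}$ with at most one nonzero digit at exceptional positions $\ge m_0$.

After blocking by $p$, the map $w\mapsto\sum w_mU_m$ is a $\delta$-valuation on $L^+$. Indeed, by (a) and (b), its difference from $\mathrm{Tr}\big(\sum_{n,i}w_{pn+i}\gamma_i\delta^n\big)$ depends only on the first $m_0$ digits, on that one exceptional digit, and on its position modulo $p$.

By Lemma 4, comparison and addition of values are regular on $L^+$. The set $L^+$ is closed under truncation and contains every string $0^n10^\omega$. So condition (1) is first-order definable from regular relations. By (F1), the greedy strings form a regular set, and addition on them is regular. ∎
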